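\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumNL}{Assumption NL}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ld}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\veps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
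\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\ }
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Int}{Int}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Failure of unique continuation for NLS]{Failure of unique continuation for nonlinear Schrödinger equations on $\R^d$ and the\\ sharp geometric condition in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we show that unique continuation from an arbitrary open set, which holds for the linear Schrödinger equation, is false for nonlinear Schrödinger equations on $\R^d$, $d\geq 2$, including the focusing and defocusing cubic equations. Given a closed convex set containing no line, we construct a nonzero solution in the Schwartz class which vanishes on this set during a prescribed interval of time. The proof combines a linear solvability result at high frequency with resonant interactions of beams, which cancel the errors at low frequency. As a consequence, unique continuation from a connected open subset of the plane holds if and only if almost every straight line meets it. For the cubic equation in the plane we also obtain solutions which are never affected by a localized damping.
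\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a solution of a Schrödinger equation vanishes in an open set $\omega$ during some interval of time. If the equation is the free linear one, Holmgren's theorem forces the solution to vanish everywhere, however small $\omega$ is. For nonlinear equations in dimension $d\geq2$, the classical results require $\omega$ to be large. So does the recent theorem of Loyola \cite{Loy25}, which assumes the Geometric Control Condition (GCC): every geodesic meets $\omega$ within a uniform time. This raises two questions.
\begin{enumerate}
\item \textbf{Need for a geometric assumption}: do these restrictions come from the methods, or can a nonzero solution really vanish on an open set?
\item \textbf{Optimal geometry}: if it can, from which sets $\omega$ does unique continuation hold?
\end{enumerate}
We answer the first question on $\R^d$ for every $d\geq 2$, and the second one on $\R^2$ for connected sets.

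\subsection{Main results on nonlinear Schrödinger equations}
We consider
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u=V(|u|^2)u\quad\text{in }(-T,T)\times\R^d,
\end{equation}
where $\Delta$ is the Euclidean Laplacian and $V\in C^\infty([0,\infty),\R)$. We only ask that the equation be nonlinear at some finite order.

\begin{assumNL}
There exists $l\geq1$ such that $V^{(l)}(0)\neq0$.
\end{assumNL}

When $V$ is real analytic, this means that $V$ is not constant. All the nonlinearities $\pm|u|^{2l}u$ with $l\geq 1$ an integer are allowed. The main theorem reads as follows.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $V$ satisfy Assumption NL. Let $K\subset\R^d$ be a nonempty closed convex set which contains no straight line. For every $T>0$, $\veps>0$ and $N\in\N$, there exists a solution $u\in C^\infty([-T,T],\cS(\R^d))$ of \eqref{eq:NLS} such that, for every $t\in[-T,T]$,
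\begin{equation*}
u(t)=0\ \text{ on }K,\qquad \partial K\subset\supp u(t),\qquad \norm{u(t)}_{H^N(\R^d)}\leq\veps .
\end{equation*}
\end{theorem}

The set $K$ may be an arbitrarily large ball, or a circular cone whose opening is as close as we wish to that of a half-space. In particular, for analytic $V$ and $d\geq2$, unique continuation from a ball holds only when the equation is linear. The restriction on $d$ is necessary, since unique continuation holds from any interval when $d=1$, see \cite{Isa93} or Lemma \ref{lem:carleman}.

In the plane, Theorem \ref{thm:main} is the exact converse of what Carleman estimates provide. The resulting condition is an almost everywhere version of the GCC, with no bound on the time needed to reach $\omega$.

\begin{theorem}\label{thm:plane}
Let $d=2$, $T>0$ and let $V$ satisfy Assumption NL. For a nonempty connected open set $\omega\subset\R^2$, the following are equivalent.
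\begin{enumerate}
\item Every bounded solution $u\in C^0([-T,T],H^1(\R^2))$ of \eqref{eq:NLS} which vanishes on $(-T,T)\times\omega$ is identically zero.
\item Almost every straight line meets $\omega$.
\item The set $\omega$ is not contained in a sector of opening less than $\pi$.
\end{enumerate}
In all cases, a solution as in {\rm(1)} vanishes on $(-T,T)\times\conv\omega$. When {\rm(1)--(3)} fail, there is one, in the Schwartz class, whose support contains the whole boundary of $\conv\omega$ at every time.
\end{theorem}

The sufficiency of (2) follows from classical arguments, which we include for completeness. The new part is its necessity. We do not claim a characterization for $d\geq3$ or for disconnected sets. Our construction also uses that rays escape to infinity, so it does not apply to compact manifolds.

\subsubsection{A consequence for stabilization}
Proofs of stabilization such as those of \cite{DGL06,Loy25} use unique continuation to exclude solutions on which the damping does not act. For the cubic equation in the plane, such solutions exist for all positive times.

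\begin{corollary}\label{cor:undamped}
Let $K\subset\R^2$ be as in Theorem \ref{thm:main}. For either sign, the equation $i\partial_tv+\Delta v=\pm|v|^2v$ has a nonzero solution $v\in C^\infty([0,\infty),\cS(\R^2))$ which vanishes on $[0,\infty)\times K$. Hence, for every bounded function $a$ supported in $K$, $v$ solves the damped equation
\begin{equation*}
i\partial_tv+\Delta v-a(x)(1-\Delta)^{-1}a(x)\partial_tv=\pm|v|^2v
\end{equation*}
without losing any mass or energy.
\end{corollary}

\subsubsection{Literature on unique continuation}
Most results view \eqref{eq:NLS} as a linear equation with the potential $V(|u|^2)$. For bounded potentials, the anisotropic Carleman estimates of Lascar and Zuily \cite{LZ82} and Isakov \cite{Isa93} give local uniqueness across pseudoconvex hypersurfaces. They allow one to enter a ball from the outside, but not to leave it. On $\R^d$, uniqueness theorems for nonlinear equations were proved by Zhang \cite{Zha97} for the one-dimensional cubic equation, by Bourgain \cite{Bou97} for compactly supported solutions, and by Kenig, Ponce and Vega \cite{KPV03} for solutions which agree outside a convex cone at two times. Ionescu and Kenig \cite{IK04} reduced the set on which the solutions agree to a half-space, and observed that no positive result was known for sets containing no half-space. By Theorem \ref{thm:main}, the half-space cannot be replaced by a closed convex cone without lines, even if the solutions agree there at all intermediate times.

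No geometric assumption is needed when the potential is analytic in time, by the theory of Tataru, Robbiano--Zuily and Hörmander \cite{Tat95,RZ98,Hor97}. Filippas, Laurent and Léautaud \cite{FLL24} showed that Gevrey regularity of order $2$ is enough. Loyola \cite{Loy25} proved that, for analytic nonlinearities on compact manifolds, analyticity in time propagates from a set satisfying the GCC. This settled the nonlinear case of a question of Dehman, Gérard and Lebeau \cite{DGL06}. A version on $\R^2$, for sets containing the exterior of a ball, is \cite[Proposition 1.5]{Loy25}. Theorem \ref{thm:main} shows that, on $\R^d$, analyticity of the nonlinearity cannot replace the geometric assumption.

In the negative direction, Lascar and Zuily \cite{LZ82} constructed local counterexamples for $i\partial_t+\Delta$ perturbed by a smooth complex potential. See Alinhac and Baouendi \cite{AB95} for operators of principal type. In these constructions the solution is built first and the potential is defined afterwards, which is not possible for \eqref{eq:NLS}. Métivier \cite{Met93} showed that Holmgren's theorem fails for certain analytic nonlinear systems designed for this purpose. We refer to \cite[Section 2]{LL26} for a recent discussion. In Theorem \ref{thm:main} the equation is prescribed, and the solution is defined on the whole space.

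\subsection{Outline of the article}
Section \ref{sec:tools} develops the two tools of the construction, a linear one for high frequencies and a nonlinear one for low frequencies. The results stated above are proved in Section \ref{sec:appl}. Appendix \ref{app:carleman} contains the Carleman argument used in Theorem \ref{thm:plane}.

\subsubsection*{Notation}
We set $P=i\partial_t+\Delta$ and $F(u)=V(|u|^2)u$. For $\zeta=(\tau,\xi)\in\R^{1+d}$ we write $\be_\zeta=e^{i(\tau t+\xi\cdot x)}$ and $p(\zeta)=-\tau-|\xi|^2$, so that $P\be_\zeta=p(\zeta)\be_\zeta$. In any dimension, $\vp$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$.

The norm of $H^m(\R^{1+d})$ is $\norm{\cdot}_m$. We fix an integer $s>\max(N,\frac{d+1}{2})$ and write $\norm{\cdot}=\norm{\cdot}_s$. The space $H^s=H^s(\R^{1+d})$ is an algebra of bounded continuous functions. We denote by $\Sigma^m$ the space with norm $\sum_{|\beta|+|\gamma|\leq m}\norm{x^\beta\partial_x^\gamma f}$.

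The construction is indexed by an integer $k$, called the \emph{generation}, and all statements are made for $k$ large enough. We set
\begin{equation*}
\ld=\ld_k=2^k,\qquad h=h_k=k^{-3},\qquad \Pi_k=\vp(D_x/\ld_k).
\end{equation*}
A quantity is \emph{negligible} if it is $O(\ld_k^{-M})$ for every $M$, uniformly in the other indices on which it depends. We write $a\lesssim b$ if $a\leq Cb$, and $a\lessapprox b$ if $a\leq C\ld_k^Cb$. The symbol $k^{O(1)}$ stands for $Ck^C$. These constants $C$ do not depend on $k$, but may depend on the number of derivatives and weights under consideration.

\section{Cancelling a source from outside a convex set}\label{sec:tools}

\subsection{Sketch of the strategy}
We approximate $K$ by a decreasing sequence of convex sets $K_k$ and look for $u=\sum_kv_k$, where $v_k$ vanishes on $K_k$ and its size decreases quickly with $k$. If $u_k=\sum_{j\geq k}v_j$, then
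\begin{equation*}
F(u)=\sum_k\big(F(u_k)-F(u_{k+1})\big).
\end{equation*}
The $k$-th term vanishes on $K_k$ and does not involve the larger pieces $v_j$, $j<k$. We are thus led to solve $Pv=f$ with $v=0$ on $K_{k+1}$, when $f=0$ on $K_k$. In general this can only be done up to an error.

At high frequency the error is negligible. Indeed, of the two opposite half-lines issued from a point outside a convex set, at least one misses the set. Each wave packet of $f$ can therefore be sent away from $K_{k+1}$, either forward or backward in time. This is a quantitative form of the splitting into outgoing and incoming waves, familiar from \cite{DH72,Ens78}.

At low frequency the error is not small, but it is localized and almost finite dimensional. We produce each of its Fourier modes through the nonlinearity, by a resonant interaction of three high-frequency beams which pass by $K$ without touching it. The frequencies are chosen so that all other interactions, up to the same order, have high frequency. What is left is smaller than the initial error and is handed to the next generation, closer to $K$.

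Cancelling a low-frequency error by high-frequency interactions is the principle of convex integration \cite{DS09}, and was used by Christ \cite{Chr05} to construct very rough solutions of nonlinear Schrödinger equations. Interactions also serve as artificial sources in control theory \cite{Sar12} and in inverse problems \cite{KLU18}. Here the amplitudes decay faster than any power of the frequencies, and the limit is smooth.

\subsection{Preliminaries}
Multiplying $u$ by $e^{iV(0)t}$ and rescaling $(t,x)$ parabolically, we may assume in the proof of Theorem \ref{thm:main} that $V(0)=0$ and $T=1$. Let $a_l=V^{(l)}(0)/l!$. We set $n=2$ if $a_1\neq0$. Otherwise $n\geq2$ is the first index with $a_n\neq0$. With $q=2n+1$, we have
\begin{equation}\label{eq:taylor}
F(u)=a_1|u|^2u+a_n|u|^{2n}u+F_*(u),\qquad \norm{F_*(u)}\lesssim\norm{u}^{q+2}\ \text{ if }\norm{u}\leq1,
\end{equation}
by the usual composition estimates in $H^s$.

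The next lemma is the only place where the assumption on $K$ is used. We write $\widehat y=(1,y)/\inn{y}\in S^d$ for $y\in\R^d$.

\begin{lemma}\label{lem:geom}
There exist $c>0$ and a decreasing family of closed convex sets $K_r$, indexed by large real $r$, with $\bigcap_rK_r=K$, such that the following holds for every $y\notin\Int K_{r-1/4}$.
\begin{enumerate}
\item There is a unit vector $e$ such that $\dist(x,y+\R e)\geq cr^{-2}\inn{x}$ for all $x\in K_r$.
\item For every unit vector $e$ there is a sign $\pm$ such that
\begin{equation*}
|y'\pm\rho e'-x|\geq cr^{-2}\big(\inn{x}+\inn{y'}+\rho\big),\qquad x\in K_r,\ \rho\geq0,
\end{equation*}
whenever $|e'-e|\leq2r^{-3}$ and $|\widehat{y'}-\widehat y|\leq2r^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal C\subset\R^{1+d}$ be the closed convex cone generated by $\{1\}\times K$. Its sections by the hyperplanes $\{X_0=1\}$ and $\{X_0=0\}$ are $K$ and the recession cone of $K$. Thus $\mathcal C$ contains no line, and there is a linear form $\ell_0$ with $\ell_0(X)\geq|X|$ on $\mathcal C$. We define
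\begin{equation*}
\mathcal C_r=\{X\ |\ \dist(X,\mathcal C)\leq\ell_0(X)/r\},\qquad K_r=\{x\ |\ (1,x)\in\mathcal C_r\}.
\end{equation*}
The sets $\mathcal C_r$ are closed convex cones decreasing to $\mathcal C$, and $\ell_0(X)\geq|X|/2$ on $\mathcal C_r$ for large $r$. Let $\delta=1/(16r^2)$. If $X\in\mathcal C_r$ and $|Z|\leq\delta|X|$, then
\begin{equation*}
\frac{\ell_0(X+Z)}{r-1/4}\geq\frac{\ell_0(X)}{r}+2\delta|X|-|Z|\geq\dist(X+Z,\mathcal C),
\end{equation*}
so that $X+Z\in\mathcal C_{r-1/4}$. Since $(1,y)$ is not interior to $\mathcal C_{r-1/4}$, there is a linear form $\ell$ of norm one with $\ell(1,y)\geq0$ and $\ell\leq0$ on $\mathcal C_{r-1/4}$. It follows that $\ell(1,x)\leq-\delta\inn{x}$ for $x\in K_r$.

As $d\geq2$, there is a unit vector $e$ with $\ell(0,e)=0$. Then $|y+\rho e-x|\geq\ell(0,y+\rho e-x)\geq\delta\inn{x}$ for all $\rho\in\R$, which is (1).

For (2), let $\ell'(X)=\ell(X)+\frac\delta2\,\widehat y\cdot X$. This form has norm at most $2$ and satisfies $\ell'(1,x)\leq-\frac\delta2\inn{x}$ and $\ell'(1,y')\geq\frac\delta4\inn{y'}$. Choosing the sign so that $\ell'(0,\pm e)\geq0$, we get $|y'\pm\rho e-x|\geq\frac\delta8(\inn{x}+\inn{y'})$. Since $\rho\leq|y'\pm\rho e-x|+|x|+|y'|$, this proves (2) for $e'=e$. Replacing $e$ by $e'$ changes the left-hand side by at most $2r^{-3}\rho$.
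\end{proof}

In particular, $K_r$ lies at distance at least $cr^{-2}$ from the complement of $K_{r-1/4}$. We can therefore fix smooth functions $\chi_r:\R^d\to[0,1]$ with
\begin{equation*}
\chi_r=0\text{ on }K_r,\qquad\chi_r=1\text{ outside }K_{r-1/4},\qquad|\partial^\beta\chi_r|\leq C_\beta r^{2|\beta|}.
\end{equation*}
We also introduce
\begin{equation*}
X_k=\{f\in H^s\ |\ f(t,x)=0\text{ if }|t|\geq4\text{ or }x\in K_k\},\qquad\Omega_k=\{|x|\leq\ld_k^2\}\setminus\Int K_{k-1/2}.
\end{equation*}

\subsection{High-frequency linear solvability}

\begin{proposition}\label{prop:linear}
There exist $\mathbb C$-linear operators $G_k$, $R_k$ and $R_k^0$ with the following properties, for every $m\in\N$.
\begin{enumerate}
\item If $f\in X_k$, then $G_kf$ vanishes on $\R\times K_{k+1}$, $R_kf\in X_{k+1}$, and
\begin{equation*}
PG_kf=f+R_kf\quad\text{for }|t|<1 .
\end{equation*}
\item The function $R_k^0f$ is supported in $[-2,2]\times\Omega_{k+1}$ and $\norm{R_k^0f}_{s+1}\leq\ld^4\norm{\Pi_kf}$. As operators from $X_k$ to $\Sigma^m$, $R_k$ has norm $\lessapprox1$ and $R_k-R_k^0$ has negligible norm.
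\item We have $\norm{\be_{-\zeta}G_k(\be_\zeta g)}_m\leq k^{O(1)}\norm{g}_m$ uniformly in $\zeta\in\R^{1+d}$, and $G_k$ has norm $\lessapprox1$ on $\Sigma^m$.
\item Let $L\geq\ld$ and $\zeta=(\tau,\xi)$ with $|\xi|\lesssim L$ and $|p(\zeta)|\gtrsim L^2$. For $g\in X_k\cap H^{s+6}$,
\begin{equation*}
\norm{\be_{-\zeta}G_k(\be_\zeta g)-p(\zeta)^{-1}g}\leq k^{O(1)}L^{-3}\norm{g}_{s+6}.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Definition of the operators.} Consider the truncated forward and backward Duhamel operators
\begin{equation*}
E^\pm f(t)=\mp i\int_{\pm t'>0}\vp(t'/5)\,e^{it'\Delta}f(t-t')\,dt'.
\end{equation*}
If $f$ is supported in $|t|\leq4$, then $PE^\pm f=f$ for $|t|<1$. These operators are Fourier multipliers on $\R^{1+d}$, with symbols $E^\pm(p(\zeta))$. Integration by parts in $t'$ gives
\begin{equation}\label{eq:symbolE}
|E^\pm(p)|\lesssim\inn{p}^{-1},\qquad E^\pm(p)=p^{-1}+O(p^{-2})\ \text{ for }|p|\geq1.
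\end{equation}

Using partitions of unity on $S^{d-1}$ and $S^d$, we write $1-\vp(\xi/\ld)=\sum_l\psi_l(\xi)$ and $1=\sum_j\theta_j(y)$, with $k^{O(1)}$ terms. Here $\xi/|\xi|$ varies by at most $h$ on $\supp\psi_l$, $\widehat y$ varies by at most $h$ on $\supp\theta_j$, and
\begin{equation*}
|\partial^\beta\psi_l(\xi)|\lesssim(h|\xi|)^{-|\beta|},\qquad\supp\psi_l\subset\{|\xi|\geq\ld\},\qquad|\partial^\beta\theta_j|\lesssim h^{-|\beta|}.
\end{equation*}
If $\supp\theta_j\not\subset K_k$, Lemma \ref{lem:geom}(2) with $r=k+\frac14$ provides a sign $\pm_{l,j}$ such that
\begin{equation}\label{eq:nonstat}
|x-y-2t\xi|\gtrsim k^{-2}\big(\inn{x}+\inn{y}+|t||\xi|\big)
\end{equation}
for all $x\in K_{k+1/4}$, $y\in\supp\theta_j$, $\xi\in\supp\psi_l$ and $\pm_{l,j}t\geq0$. For the other $j$ we have $\theta_jf=0$ when $f\in X_k$, and we choose any sign. With $\chi=\chi_{k+1/2}$ we set
\begin{gather}
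\widetilde G_k=E^+\Pi_k+\sum_{l,j}E^{\pm_{l,j}}\psi_l(D_x)\theta_j,\qquad G_k=\chi\widetilde G_k,\label{eq:defG}\\
R_k=\vp(t)[\Delta,\chi]\widetilde G_k,\qquad R_k^0=\vp(t)\vp(x/\ld^2)[\Delta,\chi]E^+\Pi_k.\notag
\end{gather}
For $f\in X_k$ we have $P\widetilde G_kf=f$ when $|t|<1$, and $\chi f=f$. This proves (1). The operator $G_k$ is made of bounded Fourier multipliers and of cutoffs whose derivatives are bounded by $k^{O(1)}$. Conjugation by $\be_\zeta$ only translates the symbols, and commuting $x$ with $e^{it'\Delta}$, $|t'|\leq10$, costs one derivative in $x$. This proves (3).

\step{Step 2. The remainder.}
When $|\xi|\leq2\ld$ we have $\inn{\zeta}\lesssim\ld^2\inn{p(\zeta)}$. Hence \eqref{eq:symbolE} gives $\norm{R^0_kf}_{s+1}\leq k^{O(1)}\ld^3\norm{\Pi_kf}$. The support property of $R_k^0f$ and the bound $\norm{R_k^0f}_{\Sigma^m}\lessapprox\norm{f}$ follow from the two cutoffs in $x$ and $\xi$.

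The coefficients of $[\Delta,\chi]$ are supported in $K_{k+1/4}$. The kernel of $e^{it\Delta}\psi_l(D_x)$ is the oscillatory integral
\begin{equation*}
(2\pi)^{-d}\int e^{i((x-y)\cdot\xi-t|\xi|^2)}\psi_l(\xi)\,d\xi .
\end{equation*}
In the situation of \eqref{eq:nonstat}, the gradient $\mathsf g=x-y-2t\xi$ of the phase satisfies $|\partial_\xi\mathsf g|\lesssim k^2|\mathsf g|/|\xi|$. Each integration by parts in $\xi$ therefore gains a factor $k^5|\xi|^{-1}(\inn{x}+\inn{y})^{-1}$. Since $|\xi|\geq\ld$, the kernel and each of its derivatives in $x$ are
\begin{equation}\label{eq:kernel}
O\big(\ld^{-M}(\inn{x}+\inn{y})^{-M}\big)\quad\text{for every }M.
\end{equation}
The same bound holds for the kernel of $e^{it\Delta}\Pi_k$ when $|t|\leq10$, $x\in K_{k+1/4}$, $|x|\geq\ld^2$ and $y\notin K_k$. Indeed, in that case $|x-y|\gtrsim k^{-2}(\inn{x}+\inn{y})$ is much larger than $|2t\xi|\leq40\ld$. These kernels account for all the terms of $R_k-R_k^0$. As $E^\pm$ are convolutions in time, derivatives in $t$ can be put on $f$, and \eqref{eq:kernel} completes the proof of (2).

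\step{Step 3. The elliptic region.}
For $|\zeta'|\leq L^{1/2}$ we have $|p(\zeta+\zeta')-p(\zeta)|\lesssim L\inn{\zeta'}$, so \eqref{eq:symbolE} gives
\begin{equation*}
|E^\pm(p(\zeta+\zeta'))-p(\zeta)^{-1}|\lesssim L^{-3}\inn{\zeta'}^6 .
\end{equation*}
This also holds for $|\zeta'|\geq L^{1/2}$, because the left-hand side is bounded. If every $E^\pm$ in \eqref{eq:defG} is replaced by the constant $p(\zeta)^{-1}$, then $G_k$ becomes $p(\zeta)^{-1}\chi$. Since $\chi g=g$, we obtain (4).
\end{proof}

\subsection{Beams}
Let $M_0$ be a large number, depending only on $d$, $n$ and $s$, which will be fixed in Lemma \ref{lem:sidon} and Proposition \ref{prop:synthesis}. We set $\vt=\ld^{-3}$.

\begin{lemma}\label{lem:beam}
Let $y\in\Omega_k$ and let $e$ be given by Lemma \ref{lem:geom}{\rm(1)} with $r=k-\frac14$. Let $L\in[\ld^{M_0},2\ld^{M_0}]$, and let $\xi\in\R^d$ satisfy $L/2\leq|\xi|\leq qL$ and make an angle at most $2\vt$ with $e$. Write $z=x-y=z_1\xi/|\xi|+z'$ with $z'\perp\xi$. There exists a Schwartz function $w=e^{i(\xi\cdot x-|\xi|^2t)}\fw\in X_k$ such that, for all $\beta\in\N^{1+d}$ and $m\in\N$:
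\begin{enumerate}
\item $|\partial^\beta\fw|\leq k^{O(1)}$, $\norm{\fw}_m\leq k^{O(1)}L^{1/2}$ and $\norm{w}_{\Sigma^m}\lessapprox1$;
\item $\vp(t)Pw$ is negligible in $\Sigma^m$;
\item $\partial^\beta\fw$ is negligible, uniformly on the set $\{|z'|\geq3h+\ld^{-4}|z|\}$;
\item $\big|\partial^\beta\big(\fw-\vp(t/2)^2\vp(z'/h)\big)\big|\lesssim\ld^4/L$ when $|z|\leq\ld^3$.
\end{enumerate}
\end{lemma}

We call $w$ a \emph{beam} of generation $k$, with center $y$, frequency $\xi$ and envelope $\fw$.

\begin{proof}
Let $a(t,z')=\vp(t/2)\vp(z'/h)$ and define
\begin{equation*}
A(t,x)=(2\pi)^{-d}\int_{\R\times\xi^\perp}e^{i(\sigma t+\kappa z_1+\eta\cdot z')}\vp\big((\sigma,\eta)/\ld\big)\,\widehat a(\sigma,\eta)\,d\sigma d\eta,
\end{equation*}
where $\kappa=\sqrt{|\xi|^2-\sigma-|\eta|^2}-|\xi|$. Since $(|\xi|+\kappa)^2+|\eta|^2=|\xi|^2-\sigma$, the function $W=e^{i(\xi\cdot x-|\xi|^2t)}A$ solves $PW=0$.

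On the domain of integration, $|\kappa|\lesssim\inn{(\sigma,\eta)}^2/L\leq 1$. Moreover, the part of $\widehat a$ removed by the cutoff is negligible. Therefore
\begin{equation}\label{eq:Anear}
|\partial^\beta A|\leq k^{O(1)},\qquad|\partial^\beta(A-a(t,z'))|\leq k^{O(1)}\inn{z_1}/L .
\end{equation}
Take $\kappa$ as a variable in place of $\sigma$, with $|d\sigma/d\kappa|=2(|\xi|+\kappa)\lesssim L$. Plancherel's theorem gives $\norm{\partial^\beta A(t)}_{L^2(\R^d)}\leq k^{O(1)}L^{1/2}$. The same change of variables shows that the spatial Fourier transform of $A(t)$ is smooth and compactly supported, and that each Schwartz seminorm of $\partial^\beta A(t)$ is $\lessapprox1$ for $|t|\leq4$.

We claim that $\partial^\beta A$ is negligible on the set in (3). Insert the definition of $\widehat a$ in the integral. The dependence of the phase on $\eta$ is through $\eta\cdot(z'-z'')+\kappa z_1$ with $|z''|\leq2h$, and $|z'-z''|\geq h+\ld^{-4}|z_1|$. For $|\gamma|\geq1$ we have $|\partial_\eta^\gamma\kappa|\lesssim\ld^{2-|\gamma|}/L$, hence $|z_1\partial_\eta^\gamma\kappa|\lesssim\ld^{-|\gamma|}|z'-z''|$ if $M_0\geq6$. Each integration by parts in $\eta$ thus gains a factor $(\ld h)^{-1}$, which proves the claim.

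The set in (3) contains $\R\times K_{k-1/4}$. Indeed, for $x\in K_{k-1/4}$ we have $|z|\leq2\ld^2\inn{x}$, and so
\begin{equation*}
|z'|\geq ck^{-2}\inn{x}-2\vt|z|\geq3h+\ld^{-4}|z| .
\end{equation*}
Combining the claim with the Schwartz bounds, we see that $\inn{x}^m\partial^\beta A$ is negligible on $[-4,4]\times K_{k-1/4}$. We take $\fw=\vp(t/2)\chi_kA$. Then $\fw-\vp(t/2)A$ and $\vp(t)Pw=\vp(t)[\Delta,\chi_k]W$ are negligible in $\cS(\R^{1+d})$, and (1)--(4) follow from the estimates on $A$.
\end{proof}

\subsection{Low-frequency sources from resonant interactions}

\subsubsection{Choice of the frequencies}
We fix at most $k^{O(1)}\ld^{2d}$ points $y_\nu\in\Omega_k$ and functions $\rho_\nu\in C_c^\infty(B(y_\nu,h),[0,1])$ such that $\sum_\nu\rho_\nu=1$ on $\Omega_k$ and $|\partial^\beta\rho_\nu|\leq k^{O(1)}$. With $\Lambda=\ld^{2d+7}$, let
\begin{equation*}
I_k=\{\iota=(\nu,\zeta)\ |\ \zeta\in\ld^{-3}\Z^{1+d},\ |\zeta|\leq\Lambda\}.
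\end{equation*}
We regard the sets $I_k$ as disjoint. We have $\#I_k\leq\ld^D$ for some $D$ depending only on $d$.

For each $\nu$, let $e$ be the vector attached to $y_\nu$ in Lemma \ref{lem:beam}, let $e'\perp e$ be a unit vector, and set
\begin{equation*}
\xi_1^0=(n-1)e+\vt e',\qquad\xi_2^0=(n+1)e+\vt e',\qquad\xi_3^0=2ne .
\end{equation*}
Let $\iota=(\nu,\zeta)\in I_k$ with $\zeta=(\sigma,\eta)$. Given $L=L_\iota\in[\ld^{M_0},2\ld^{M_0}]$, we define
\begin{equation*}
\xi_{\iota,1}=L\xi_1^0+\mu e,\quad\xi_{\iota,2}=L\xi_2^0+\mu e,\quad\xi_{\iota,3}=L\xi_3^0+\eta,\quad\text{where }\mu=\eta\cdot e+\frac{\sigma+|\eta|^2}{4nL}.
\end{equation*}
For $M_0$ large we have $|\xi_{\iota,j}-L\xi_j^0|\leq2\Lambda$, and Lemma \ref{lem:beam} provides three beams $w_{\iota,j}$ with center $y_\nu$ and frequencies $\xi_{\iota,j}$. Since $|\xi_{\iota,2}|^2-|\xi_{\iota,1}|^2=4nL^2+4L\mu$, we have the resonance relations
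\begin{equation}\label{eq:resonance}
n\xi_{\iota,1}-n\xi_{\iota,2}+\xi_{\iota,3}=\eta,\qquad-n|\xi_{\iota,1}|^2+n|\xi_{\iota,2}|^2-|\xi_{\iota,3}|^2=\sigma .
\end{equation}
In other words, the phase of $w_{\iota,1}^n\overline{w}_{\iota,2}^{\,n}w_{\iota,3}$ is exactly $\be_\zeta$. We now exclude every other relation of length at most $q$.

\begin{lemma}\label{lem:sidon}
If $M_0$ is large enough, the numbers $L_\iota$, for all large generations, can be chosen so that the following holds. Let $(n_{\iota,j})$ be integers with $0<\sum|n_{\iota,j}|\leq q$. Assume that none of the vectors $\mathbf n_\iota=(n_{\iota,1},n_{\iota,2},n_{\iota,3})$ equals $\pm(n,-n,1)$, and let $k$ be the highest generation for which some $\mathbf n_\iota$ is nonzero. Then
\begin{equation*}
\Big|\sum_{\iota,j}n_{\iota,j}\xi_{\iota,j}\Big|\geq\ld_k^2 .
\end{equation*}
\end{lemma}

\begin{proof}
We enumerate the indices by increasing generation and choose the $L_\iota$ one at a time. Consider a family whose last nonzero vector is $\mathbf n_\iota=(n_1,n_2,n_3)$, with $\iota\in I_k$. The vector
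\begin{equation*}
\Xi=\sum_jn_j\xi_j^0=\big((n-1)n_1+(n+1)n_2+2nn_3\big)e+(n_1+n_2)\vt e'
\end{equation*}
vanishes only if $\mathbf n_\iota=n_3(n,-n,1)$. This is excluded, since $\sum_j|n_j|\leq q$ would force $n_3=\pm1$. Hence $|\Xi|\geq\vt$. Up to an error of size $2q\Lambda$, the sum to be estimated equals $L_\iota\Xi+\Xi'$, where $\Xi'$ has already been chosen. The inequality $|L_\iota\Xi+\Xi'|\geq3q\Lambda$, which suffices, holds outside an interval of length at most $6q\Lambda/\vt$. There are $O(\ld^{Dq})$ families to consider. If $M_0>Dq+2d+10$, the corresponding intervals do not cover $[\ld^{M_0},2\ld^{M_0}]$.
\end{proof}

\subsubsection{Nonresonant interactions}
A \emph{cubic monomial} is a product $w\overline{w'}w''$ of beams. A \emph{monomial of degree $q$} is a product of $n+1$ beams and $n$ conjugates of beams. When $a_1\neq0$, so that $q=5$, we also give this name to
\begin{equation*}
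w\overline{w'}\,G_j\fm\qquad\text{and}\qquad ww'\,\overline{G_j\fm},
\end{equation*}
where $w,w'$ are beams, $\fm$ is a cubic monomial and $j$ is the lowest generation occurring in $\fm$. A monomial of degree $q$ is \emph{resonant} if for some $\iota$ its factors, counted with their conjugations, are $n$ copies of $w_{\iota,1}$, $n$ copies of $\overline w_{\iota,2}$ and one copy of $w_{\iota,3}$. All the other monomials, including the cubic ones, are \emph{nonresonant}.

\begin{lemma}\label{lem:nonres}
If $\fm$ is a nonresonant monomial whose beams have generations in $[k-1,(q+2)k]$, then $\norm{\Pi_k\fm}$ is negligible, uniformly in $\fm$.
\end{lemma}

\begin{proof}
Write $\fm=\be_{\zeta}\,g$, where $\zeta=(\tau,\xi)$ is the signed sum of the space-time frequencies of the beams. Then $|\zeta|\lessapprox1$. The coefficients of this sum add up to $1$, so Lemma \ref{lem:sidon} applies and $|\xi|\geq\ld_k^2/4$. By Lemma \ref{lem:beam}(1) and Proposition \ref{prop:linear}(3), $\norm{g}_m\leq C_m\ld_k^C$ with an exponent $C$ independent of $m$. Only the spatial frequencies of $g$ larger than $\ld_k^2/8$ contribute to $\Pi_k\fm$. Thus $\norm{\Pi_k\fm}\lesssim\inn{\zeta}^s\ld_k^{-2(m-s)}\norm{g}_m$ for every $m\geq s$.
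\end{proof}

\subsubsection{Resonant interactions}
For $\iota\in I_k$, writing $w_j=w_{\iota,j}$, we define
\begin{equation}\label{eq:defD}
\begin{split}
\mathcal D_\iota={}&(n+1)a_n\,w_1^n\overline w_2^{\,n}w_3+a_1^2\Big(4w_1\overline w_2\,G_k(w_1\overline w_2w_3)+2w_3\overline w_2\,G_k(w_1^2\overline w_2)\\
&+w_1^2\,\overline{G_k(w_2^2\overline w_3)}+2w_1w_3\,\overline{G_k(w_2^2\overline w_1)}\Big).
\end{split}
\end{equation}
This is the combination in which the resonant monomials will appear in the equation.

\begin{proposition}\label{prop:synthesis}
If $M_0$ is large enough, there exist linear forms $c_\iota$, $\iota\in I_k$, with $|c_\iota(\phi)|\lessapprox\norm{\phi}_0$, such that for every $\phi\in H^{s+1}(\R^{1+d})$ supported in $[-2,2]\times\Omega_k$,
\begin{equation*}
\Big\|\phi-\sum_{\iota\in I_k}c_\iota(\phi)\mathcal D_\iota\Big\|\leq\ld^{-5}\norm{\phi}_{s+1}.
\end{equation*}
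\end{proposition}

\begin{proof}
In this proof, $C_1$ denotes exponents which depend on $d,n,s$ but not on $M_0$. Let $\iota=(\nu,\zeta)$, $L=L_\iota$ and $z=x-y_\nu$.

\step{Step 1. The product of the beams.}
Let $\pi_j$ be the orthogonal projection onto $(\xi_j^0)^\perp$ and
\begin{equation*}
\Phi_\nu=\vp(t/2)^{2q}\,\vp(\pi_1z/h)^n\,\vp(\pi_2z/h)^n\,\vp(\pi_3z/h).
\end{equation*}
This function does not depend on $\zeta$, and it equals $1$ on $[-2,2]\times B(y_\nu,h)$. The angle between $\xi_1^0$ and $\xi_3^0$ is at least $\vt/n$, and so is the angle between $\xi_{\iota,1}$ and $\xi_{\iota,3}$. For either pair, $z$ lies at distance at least $\vt|z|/(3n)$ from one of the two lines they span. When $|z|\geq\ld^3$, this is larger than $3h+\ld^{-4}|z|$. In that region $\Phi_\nu=0$, and at each point one of $\fw_1$, $\fw_3$ is negligible with all its derivatives, by Lemma \ref{lem:beam}(3). Estimating $\fw_2$ in $H^s$, we find that the product is negligible in $H^s$ there.

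When $|z|\leq\ld^3$, we use Lemma \ref{lem:beam}(4) and the fact that the directions of $\xi_{\iota,j}$ and $\xi_j^0$ differ by $O(\Lambda/L)$. In view of \eqref{eq:resonance} and $|\zeta|\leq\Lambda$, we obtain
\begin{equation}\label{eq:product}
\norm{w_1^n\overline w_2^{\,n}w_3-\Phi_\nu\be_\zeta}\lesssim\ld^{C_1}L^{-1}.
\end{equation}

\step{Step 2. The interaction coefficient.}
Assume that $a_1\neq0$, so that $n=2$. The value of $p$ at the space-time frequency of $w_j\overline w_lw_m$ is
\begin{equation*}
|\xi_j|^2-|\xi_l|^2+|\xi_m|^2-|\xi_j-\xi_l+\xi_m|^2=-2(\xi_j-\xi_l)\cdot(\xi_m-\xi_l),
\end{equation*}
where $\xi_j=\xi_{\iota,j}$. We have $\xi_1^0-\xi_2^0=-2e$ and $\xi_3^0-\xi_2^0=e-\vt e'$. For the four cubic monomials in \eqref{eq:defD}, in order, these values are therefore
\begin{equation*}
4L^2,\qquad-8L^2,\qquad-2(1+\vt^2)L^2,\qquad-8L^2,
\end{equation*}
up to $O(L\Lambda)$. By Proposition \ref{prop:linear}(4) and Lemma \ref{lem:beam}(1), we may replace $G_k$ in \eqref{eq:defD} by the division by these numbers. The error on the envelopes is at most $k^{O(1)}\Lambda L^{-5/2}$ in $H^s$. The two remaining envelopes are bounded in $C^s$ by $k^{O(1)}$, and the total phase is $\be_\zeta$. Now
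\begin{equation}\label{eq:coefficient}
\frac44-\frac28-\frac1{2(1+\vt^2)}-\frac28=\frac{\vt^2}{2(1+\vt^2)}.
\end{equation}
Whether or not $a_1$ vanishes, we deduce from \eqref{eq:product} that
\begin{equation*}
\norm{\mathcal D_\iota-\Gamma_\iota\Phi_\nu\be_\zeta}\lesssim\big(|a_n|+a_1^2L^{-2}\big)\ld^{C_1}L^{-1/2},\qquad\Gamma_\iota=(n+1)a_n+\frac{a_1^2\vt^2}{2(1+\vt^2)L^2}.
\end{equation*}
Considering separately the cases $a_n\neq0$ and $a_n=0$, we see that $|\Gamma_\iota|\gtrsim\vt^2(|a_n|+a_1^2L^{-2})>0$. Hence, if $M_0$ is large enough,
\begin{equation}\label{eq:onemode}
\norm{\Gamma_\iota^{-1}\mathcal D_\iota-\Phi_\nu\be_\zeta}\leq\ld^{-D-6},\qquad|\Gamma_\iota|^{-1}\lessapprox1 .
\end{equation}

\step{Step 3. Fourier series.}
The cube $Q=[-\pi\ld^3,\pi\ld^3]^{1+d}$ contains the supports of $\Phi_\nu$ and $\rho_\nu\phi$ in its interior. Let $\phi_{\nu,\zeta}$, $\zeta\in\ld^{-3}\Z^{1+d}$, be the Fourier coefficients of $\rho_\nu\phi$ on $Q$. They satisfy $|\phi_{\nu,\zeta}|\leq\norm{\phi}_0$, and
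\begin{equation*}
\phi=\sum_\nu\Phi_\nu\rho_\nu\phi=\sum_\nu\sum_\zeta\phi_{\nu,\zeta}\,\Phi_\nu\be_\zeta .
\end{equation*}
The terms with $|\zeta|>\Lambda$ contribute at most $k^{O(1)}\ld^{2d}\Lambda^{-1}\norm{\phi}_{s+1}\leq\ld^{-6}\norm{\phi}_{s+1}$ in $H^s$. We set $c_\iota(\phi)=\phi_{\nu,\zeta}/\Gamma_\iota$ and conclude with \eqref{eq:onemode} and $\#I_k\leq\ld^D$.
\end{proof}

\begin{remark}
In the plane, the beams available near a regular point of $\partial K$ are almost parallel. A cubic interaction with zero output frequency needs two orthogonal beams, which explains why we go to order five for the cubic equation. The coefficient \eqref{eq:coefficient} vanishes for $\vt=0$, as one expects from the integrability of the one-dimensional cubic equation \cite{ZS88}. The small tilt $\vt$ makes it nonzero at a polynomial cost.
\end{remark}

\section{Applications to the nonlinear Schrödinger equation}\label{sec:appl}

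\subsection{Failure of unique continuation}
The beams and the operators of Section \ref{sec:tools} are now fixed for all large $k$. It remains to choose their amplitudes.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1. The amplitudes.} Let $\veps_k$ be a negligible sequence which bounds the following three quantities: the norm of $R_k-R_k^0$ from $X_k$ to $H^s$; the norms $\norm{\vp(t)Pw}$ for the beams of generation $k$; and the norms $\norm{\Pi_k\fm}$ in Lemma \ref{lem:nonres}. We choose a nondecreasing sequence $\tau_k\to\infty$, with $0\leq\tau_k\leq\sqrt k$, growing so slowly that $\veps_k\leq\ld_k^{-(q+2)\tau_k}$ for large $k$. The sequence
\begin{equation*}
\al_k=2^{-(\tau_1+\dots+\tau_k)}
\end{equation*}
is negligible and satisfies, for large $k$,
\begin{equation}\label{eq:alpha}
\veps_k\leq\al_k^{q+2},\qquad\al_{(q+2)k}\leq\al_k^{q+2},\qquad\al_{k-1}\leq2^{\sqrt k}\al_k .
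\end{equation}
We write $\cO(\al_k^a)$ for a function whose $H^s$ norm is $\lessapprox\al_k^a$. For any $a'<a$, such a norm is $o(\al_k^{a'})$. Since $\al_{j+1}/\al_j\to0$, we also have $\sum_{j\geq k-1}\cO(\al_j^a)=\cO(\al_k^a)$ for $a>0$.

\step{Step 2. The fixed point problem.}
Let $k_0$ be large. None of the constants below depends on $k_0$. Let $\mathcal K$ be the set of sequences $r=(r_k)_{k\geq k_0}$ such that
\begin{equation}\label{eq:setK}
r_k\in X_k,\qquad\norm{r_k}\leq\al_k^{q-1/2},\qquad\norm{\Pi_kr_k}\leq\al_k^{q+1}.
\end{equation}
By convention, the functions $r_k$, $g_k$ and $f_k$ are zero for $k=k_0-1$. Given $r\in\mathcal K$, set $\phi_k=R_{k-1}^0r_{k-1}$. By Proposition \ref{prop:linear}(2), $\phi_k$ is supported in $[-2,2]\times\Omega_k$ and
\begin{equation}\label{eq:phik}
\norm{\phi_k}_{s+1}\leq\ld_k^4\al_{k-1}^{q+1}.
\end{equation}
We superpose the beams of generation $k$ as follows:
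\begin{equation*}
b_k=\sum_{\iota\in I_k}\big(\al_kw_{\iota,1}+\al_kw_{\iota,2}+\al_k^{1-q}c_\iota(\phi_k)w_{\iota,3}\big),\qquad B_k=\sum_{j\geq k}b_j .
\end{equation*}
By \eqref{eq:phik}, the coefficient of $w_{\iota,3}$ is $\lessapprox\al_k^2$. Thus all the coefficients have modulus at most $\al_k$, and $b_k$ and $B_k$ are $\cO(\al_k)$. Next, we define
\begin{gather*}
g_k=a_1\big(|B_k|^2B_k-|B_{k+1}|^2B_{k+1}\big),\qquad f_k=g_k+r_k,\\
v_k=b_k+G_{k-1}f_{k-1},\qquad u_k=\sum_{j\geq k}v_j .
\end{gather*}
We have $g_k=\cO(\al_k^3)$ and $u_k=\cO(\al_k)$. Since $g_k$ vanishes wherever $b_k$ does, $g_k$ and $f_k$ belong to $X_k$. Moreover $v_k=0$ on $\R\times K_k$. Finally, we set
\begin{equation}\label{eq:map}
(\mathcal Tr)_k=\vp(t/2)\big(F(u_k)-F(u_{k+1})-g_k\big)-\vp(t)Pb_k-R_{k-1}f_{k-1}.
\end{equation}
This function belongs to $X_k$, because $u_k=u_{k+1}$ on $\R\times K_k$.

\step{Step 3. The map $\mathcal T$ preserves $\mathcal K$.}
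Let $Z_k=\sum_{j\geq k-1}G_jg_j$. Then $Z_k=\cO(\al_k^3)$ and $u_k=B_k+Z_k+\cO(\al_k^{q-1/2})$. Recall that $q=5$ if $a_1\neq0$, while $Z_k=0$ if $a_1=0$. In both cases \eqref{eq:taylor} gives
\begin{equation*}
F(u_k)=a_1|B_k|^2B_k+\mathcal N_k+\cO(\al_k^{q+3/2}),
\end{equation*}
where
\begin{equation*}
\mathcal N_k=a_n|B_k|^{2n}B_k+a_1\big(2|B_k|^2Z_k+B_k^2\overline{Z_k}\big)=\cO(\al_k^q).
\end{equation*}

We expand $g_k$ into cubic monomials, and $\mathcal N_k$ and $\mathcal N_{k+1}$ into monomials of degree $q$. All the beams involved have generation at least $k-1$. There are three kinds of terms.
\begin{itemize}
\item The resonant monomials attached to an index $\iota\in I_j$ occur in $\mathcal N_k$ exactly when $j\geq k$. Counting the orderings of their factors, we find that they add up to $\al_j^{2n}\al_j^{1-q}c_\iota(\phi_j)\mathcal D_\iota=c_\iota(\phi_j)\mathcal D_\iota$. In $\mathcal N_k-\mathcal N_{k+1}$, only those with $j=k$ survive.
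\item The number of nonresonant monomials whose beams all have generation at most $(q+2)k$ is $\lessapprox1$. Their coefficients are bounded, and each of them satisfies $\norm{\Pi_k\fm}\leq\veps_k\leq\al_k^{q+2}$.
\item The other nonresonant monomials contain a beam of generation $j>(q+2)k$. The sum of the norms of the terms of $b_j$, multiplied by $1+\norm{G_j}_{H^s\to H^s}$, is at most $C\ld_j^C\al_j$, and this sequence is summable. As $H^s$ is an algebra, the total contribution of these monomials has norm $\lesssim\sum_{j>(q+2)k}\ld_j^C\al_j\lessapprox\al_k^{q+2}$, by \eqref{eq:alpha}.
\end{itemize}
We conclude that
\begin{equation}\label{eq:lowpart}
\Pi_kg_k=\cO(\al_k^{q+2}),\qquad\Pi_k(\mathcal N_k-\mathcal N_{k+1})=\Pi_k\sum_{\iota\in I_k}c_\iota(\phi_k)\mathcal D_\iota+\cO(\al_k^{q+2}).
\end{equation}
The first estimate, Proposition \ref{prop:linear}(2) and \eqref{eq:alpha} give
\begin{equation*}
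R_{k-1}f_{k-1}=\phi_k+R^0_{k-1}g_{k-1}+(R_{k-1}-R^0_{k-1})f_{k-1}=\phi_k+\cO(\al_k^{q+2}).
\end{equation*}
We also have $\vp(t)Pb_k=\cO(\al_k^{q+2})$ and $\phi_k=\vp(t/2)\phi_k$. Therefore
\begin{equation*}
(\mathcal Tr)_k=\vp(t/2)\big(\mathcal N_k-\mathcal N_{k+1}-\phi_k\big)+\cO(\al_k^{q+3/2}).
\end{equation*}
In particular $\norm{(\mathcal Tr)_k}\lessapprox\al_k^q$. Since $\Pi_k$ commutes with $\vp(t/2)$, we deduce from \eqref{eq:lowpart}, Proposition \ref{prop:synthesis}, \eqref{eq:phik} and \eqref{eq:alpha} that
\begin{equation*}
\norm{\Pi_k(\mathcal Tr)_k}\lesssim\ld_k^{-5}\norm{\phi_k}_{s+1}+\ld_k^C\al_k^{q+3/2}\leq\big(2^{-k+(q+1)\sqrt k}+\ld_k^C\al_k^{1/2}\big)\al_k^{q+1}.
\end{equation*}
The factor in parentheses tends to zero. Hence $\mathcal Tr\in\mathcal K$ if $k_0$ is large enough.

\step{Step 4. Existence of the solution.}
The set $\mathcal K$ is a countable product of nonempty, closed, bounded and convex subsets of $H^s$. For the product of the weak topologies, it is compact and metrizable. We check that $\mathcal T$ is sequentially continuous. Along a convergent sequence in $\mathcal K$, each number $c_\iota(\phi_k)$ converges. The series above converge uniformly on $\mathcal K$. Thus $b_k$, $Pb_k$ and $g_k$ converge strongly in $H^s$, while $f_k$, $R_kf_k$ and $u_k$ converge weakly. By Rellich's theorem, $u_k$ converges locally uniformly. Then so does $F(u_k)$, which is bounded in $H^s$ and hence converges weakly.

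By the Schauder--Tychonoff theorem, a continuous map from a nonempty compact convex subset of a Hausdorff locally convex space into itself has a fixed point. Let $r=\mathcal Tr$ and $u=u_{k_0}$. For $|t|<1$, Proposition \ref{prop:linear}(1) and \eqref{eq:map} give
\begin{equation*}
Pv_k=Pb_k+f_{k-1}+R_{k-1}f_{k-1}=F(u_k)-F(u_{k+1})+f_{k-1}-f_k .
\end{equation*}
Summing over $k\geq k_0$, we obtain $Pu=F(u)$ in $(-1,1)\times\R^d$. Each $v_k$ vanishes on $\R\times K$, and so does $u$. Finally $\sup_t\norm{u(t)}_{H^N}\lesssim\norm{u}\lesssim\ld_{k_0}^C\al_{k_0}$, which is as small as we wish.

\step{Step 5. Regularity and decay.}
For every $m$, the functions $b_k$, $g_k$, $\vp(t)Pb_k$ and $R_{k-1}f_{k-1}$ are negligible in $\Sigma^m$. This follows from Lemma \ref{lem:beam} and Proposition \ref{prop:linear}(2), since $\al_k$ is negligible. By \eqref{eq:map} and Proposition \ref{prop:linear}(3), we thus have $v_{k_0}=b_{k_0}$ and
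\begin{equation}\label{eq:recursion}
v_{k+1}=G_k\Big(\vp(t/2)\big(F(u_k)-F(u_{k+1})\big)\Big)+\widetilde v_k,
\end{equation}
where $\widetilde v_k$ belongs to every $\Sigma^m$ and is negligible there.

We show by induction on $m$ that $\norm{\partial_x^\gamma v_k}$ is finite and negligible for $|\gamma|\leq m$. This is known for $m=0$. Assume it for $m$, let $|\gamma|=m$, and let $\delta$ be a difference quotient in one of the space variables. The sum $S=\sum_k\norm{\delta\partial_x^\gamma v_k}$ is finite. By the chain rule,
\begin{equation*}
\norm{\delta\partial_x^\gamma F(u_k)}\leq C\norm{u_k}^2\norm{\delta\partial_x^\gamma u_k}+\veps'_k,
\end{equation*}
where $C$ does not depend on $m$. Here and below, $\veps'_k$ denotes negligible sequences which depend on $m$ but not on the step of $\delta$. The Fourier multipliers in \eqref{eq:defG} commute with $\delta\partial_x^\gamma$, and the terms in which a derivative falls on a cutoff are controlled by the induction hypothesis. Hence \eqref{eq:recursion} gives
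\begin{equation}\label{eq:bootstrap}
\norm{\delta\partial_x^\gamma v_{k+1}}\leq C\ld_k^C\al_k^2\,S+\veps'_k,
\end{equation}
still with $C$ independent of $m$. We may assume that $k_0$ was chosen so that $\sum_{k\geq k_0}C\ld_k^C\al_k^2\leq\frac12$. Summing \eqref{eq:bootstrap} shows that $S$ is bounded independently of the step. Returning to \eqref{eq:bootstrap} and letting the step tend to zero, we complete the induction.

For the weights, write $F(u_k)-F(u_{k+1})=\int_0^1DF(u_{k+1}+\theta v_k)v_k\,d\theta$. By the above, the coefficient of $v_k$ and all its derivatives in $x$ are negligible in $H^s$. So \eqref{eq:recursion} gives $\norm{v_{k+1}}_{\Sigma^m}\leq\veps'_k(1+\norm{v_k}_{\Sigma^m})$. By induction on $k$ these norms are finite, and they are summable because $\veps'_k$ is. Thus $u\in\Sigma^m$ for all $m$, and $u\in C^0([-1,1],\cS(\R^d))$. Smoothness in time follows from the equation.

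\step{Step 6. The support reaches $\partial K$.}
Let $x_0\in\partial K$ and $|t|\leq1$. Since $K_r$ decreases to $K$, the distance from $x_0$ to $\partial K_{k-1/2}$ tends to zero. For large $k$ we can therefore choose $\iota=(\nu,\zeta)\in I_k$ such that $y_\nu$ lies within $h$ of $\partial K_{k-1/2}$ and $y_\nu\to x_0$ as $k\to\infty$. The ball $B(y_\nu,h)$ is then contained in $K_{k-1}$. On this ball we have $u=u_k$, and $u_k=B_k+\cO(\al_k^3)$. Consider
\begin{equation*}
J_k=\int u(t,x)\,\vp\big(2(x-y_\nu)/h\big)\,e^{-i\xi_{\iota,1}\cdot x}\,dx .
\end{equation*}
By Lemma \ref{lem:beam}(4), the contribution of $\al_kw_{\iota,1}$ has modulus $\gtrsim\al_kh^d$. The other beams with generation in $[k,(q+2)k]$ have frequencies at distance at least $\ld_k^2$ from $\xi_{\iota,1}$, by Lemma \ref{lem:sidon}. Integration by parts and Lemma \ref{lem:beam}(1) show that together they contribute $\al_k$ times a negligible quantity. All the remaining terms contribute $\lessapprox\al_k^3$. Hence $J_k\neq0$ for large $k$, and $x_0\in\supp u(t)$.
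\end{proof}

\subsection{Unique continuation in the plane}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $u$ be a bounded solution in $C^0([-T,T],H^1)$ which vanishes on $(-T,T)\times\omega$. It satisfies $|Pu|\leq M|u|$ for some $M$. Let $U\supset\omega$ be the largest open set such that $u=0$ on $(-T,T)\times U$.

\step{Step 1. Propagation to the convex hull.}
Let $x_1,x_2,x_3$ be the vertices of a nondegenerate triangle whose sides $[x_1,x_2]$ and $[x_2,x_3]$ lie in $U$. Extend these sides slightly beyond $x_1$ and $x_3$, within $U$. We obtain a larger triangle $\mathsf T$ with apex $x_2$. There is a closed disc $\overline B(x_*,R)$ which contains the base of $\mathsf T$ and does not meet the original triangle. Outside this disc, the boundary of $\mathsf T$ lies in $U$. Thus Lemma \ref{lem:carleman} applies to $v=\mathbf 1_{\mathsf T}u$, with $\varrho(x)=|x-x_*|$, and shows that $[x_1,x_3]\subset U$.

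Two points of a component of $U$ can be joined by a polygonal path in $U$. Removing its vertices one at a time, we see that the component is convex. In particular $\conv\omega\subset U$.

\step{Step 2. The alternative.}
Let $K$ be the closure of the open convex set $\conv\omega$. Suppose first that $K$ contains a line. Then $\conv\omega$ is an open strip, an open half-plane or the plane, and (3) holds. Every line transverse to the given one has points of $\omega$ on both sides, so it meets the connected set $\omega$. This gives (2). In suitable coordinates $(x',x'')$, Step 1 shows that $u$ vanishes in a strip around $\{x'=0\}$. For $b>1$, we apply Lemma \ref{lem:carleman} to $v=\mathbf 1_{\{0<x'<b\}}u$, with $\varrho(x)=|x'-b|$ and $R=1$. We get $u=0$ for $0<x'<b-1$. Letting $b\to\infty$ and arguing in the same way for $x'<0$, we obtain (1).

Suppose now that $K$ contains no line. Then it is contained in two half-planes whose boundaries are not parallel, so (3) fails. The lines which miss a sector of opening less than $\pi$ contain a nonempty open set of lines, so (2) fails. Theorem \ref{thm:main} applied to $K$ shows that (1) fails, and gives the last assertion.
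\end{proof}

\subsection{Undamped solutions}

\begin{proof}[Proof of Corollary \ref{cor:undamped}]
After a translation, $0\in K$. Let $u$ be given by Theorem \ref{thm:main} with $T=1$. By the pseudoconformal invariance of the cubic equation in the plane,
\begin{equation*}
v(t,x)=\frac1{1+t}\exp\Big(\frac{i|x|^2}{4(1+t)}\Big)\,u\Big(\frac t{1+t},\frac x{1+t}\Big)
\end{equation*}
is a solution for $t\geq0$. It is nonzero and belongs to $C^\infty([0,\infty),\cS(\R^2))$. It vanishes for $x\in(1+t)K$, a set which contains $K$ by convexity.
\end{proof}

\appendix

\section{A Carleman estimate with convex weight}\label{app:carleman}

The following lemma is classical in substance, see \cite{LZ82,Isa93,EKPV06}. We prove it in the form used above.

\begin{lemma}\label{lem:carleman}
Let $\pi$ be a nonzero orthogonal projection of $\R^d$, $x_*\in\R^d$ and $\varrho(x)=|\pi(x-x_*)|$. Let $I$ be an open interval and $0<R<R'$. Assume that $v\in L^2(I,H^1(\{\varrho>R\}))$ satisfies $|Pv|\leq M|v|$ in $I\times\{\varrho>R\}$ and vanishes where $\varrho\geq R'$. Then $v=0$ in $I\times\{\varrho>R\}$.
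\end{lemma}

\begin{proof}
Let $t_0\in I$ and $\veps>0$ with $[t_0-2\veps,t_0+2\veps]\subset I$. Set $\beta=(R'/\veps)^2$ and $\Psi=\varrho^2-\beta(t-t_0)^2$. For $\tau>0$, the symmetric and antisymmetric parts of $e^{\tau\Psi}Pe^{-\tau\Psi}$ are
\begin{equation*}
\mathsf S=P+4\tau^2\varrho^2,\qquad\mathsf A=-\tau\big(2\nabla\Psi\cdot\nabla+\Delta\Psi+i\partial_t\Psi\big).
\end{equation*}
Their commutator is $[\mathsf S,\mathsf A]=-8\tau\operatorname{div}(\pi\nabla)+32\tau^3\varrho^2-2\beta\tau$. Since $\norm{(\mathsf S+\mathsf A)g}_0^2\geq\inn{[\mathsf S,\mathsf A]g,g}$, we obtain
\begin{equation}\label{eq:carleman}
(32\tau^3R^2-2\beta\tau)\norm{e^{\tau\Psi}g}_0^2\leq\norm{e^{\tau\Psi}Pg}_0^2,\qquad g\in C_c^\infty(\R\times\{\varrho>R\}).
\end{equation}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,R+\veps/2]$ and to $1$ on $[R+\veps,\infty)$. By truncation in the directions of $\ker\pi$ and mollification, \eqref{eq:carleman} applies to $g=\vp((t-t_0)/\veps)\chi(\varrho)v$. The terms of $Pg$ in which a cutoff is differentiated belong to $L^2$ and are supported in $\{\Psi\leq(R+\veps)^2\}$. The remaining term is bounded by $M|g|$ and is absorbed for large $\tau$. Hence $\norm{e^{\tau\Psi}g}_0\leq Ce^{\tau(R+\veps)^2}$. Letting $\tau\to\infty$, we find that $v=0$ in $\{\Psi>(R+\veps)^2\}$. As $t_0$ and $\veps$ vary, these open sets cover $I\times\{\varrho>R\}$.
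\end{proof}

\begin{thebibliography}{EKPV06}

\bibitem[AB95]{AB95} S.~Alinhac and M.~S. Baouendi, \emph{A non uniqueness result for operators of principal type}, Math. Z. \textbf{220} (1995), 561--568.

\bibitem[Bou97]{Bou97} J.~Bourgain, \emph{On the compactness of the support of solutions of dispersive equations}, Internat. Math. Res. Notices (1997), no.~9, 437--447.

\bibitem[Chr05]{Chr05} M.~Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schrödinger equation}, arXiv:math/0503366.

\bibitem[DGL06]{DGL06} B.~Dehman, P.~Gérard and G.~Lebeau, \emph{Stabilization and control for the nonlinear Schrödinger equation on a compact surface}, Math. Z. \textbf{254} (2006), 729--749.

\bibitem[DH72]{DH72} J.~J. Duistermaat and L.~Hörmander, \emph{Fourier integral operators. II}, Acta Math. \textbf{128} (1972), 183--269.

\bibitem[DS09]{DS09} C.~De Lellis and L.~Székelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. \textbf{170} (2009), 1417--1436.

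\bibitem[EKPV06]{EKPV06} L.~Escauriaza, C.~E. Kenig, G.~Ponce and L.~Vega, \emph{On uniqueness properties of solutions of Schrödinger equations}, Comm. Partial Differential Equations \textbf{31} (2006), 1811--1823.

\bibitem[Ens78]{Ens78} V.~Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering. I. Short range potentials}, Comm. Math. Phys. \textbf{61} (1978), 285--291.

\bibitem[FLL24]{FLL24} S.~Filippas, C.~Laurent and M.~Léautaud, \emph{Unique continuation for Schrödinger operators with partially Gevrey coefficients}, arXiv:2401.14820.

\bibitem[Hör97]{Hor97} L.~Hörmander, \emph{On the uniqueness of the Cauchy problem under partial analyticity assumptions}, in Geometrical Optics and Related Topics, Birkhäuser, 1997, 179--219.

\bibitem[IK04]{IK04} A.~D. Ionescu and C.~E. Kenig, \emph{$L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schrödinger equations}, Acta Math. \textbf{193} (2004), 193--239.

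\bibitem[Isa93]{Isa93} V.~Isakov, \emph{Carleman type estimates in an anisotropic case and applications}, J. Differential Equations \textbf{105} (1993), 217--238.

\bibitem[KLU18]{KLU18} Y.~Kurylev, M.~Lassas and G.~Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. \textbf{212} (2018), 781--857.

\bibitem[KPV03]{KPV03} C.~E. Kenig, G.~Ponce and L.~Vega, \emph{On unique continuation for nonlinear Schrödinger equations}, Comm. Pure Appl. Math. \textbf{56} (2003), 1247--1262.

\bibitem[LL26]{LL26} C.~Laurent and C.~Loyola, \emph{Global propagation of analyticity and unique continuation for semilinear conservative PDEs}, arXiv:2602.11240.

\bibitem[Loy25]{Loy25} C.~Loyola, \emph{Unique continuation and stabilization for nonlinear Schrödinger equations under the Geometric Control Condition}, arXiv:2510.14632.

\bibitem[LZ82]{LZ82} R.~Lascar and C.~Zuily, \emph{Unicité et non unicité du problème de Cauchy pour une classe d'opérateurs différentiels à caractéristiques doubles}, Duke Math. J. \textbf{49} (1982), 137--162.

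\bibitem[Mét93]{Met93} G.~Métivier, \emph{Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems}, Invent. Math. \textbf{112} (1993), 217--222.

\bibitem[RZ98]{RZ98} L.~Robbiano and C.~Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. \textbf{131} (1998), 493--539.

\bibitem[Sar11]{Sar12} A.~Sarychev, \emph{Controllability of the cubic Schroedinger equation via a low-dimensional source term}, arXiv:1105.1728.

\bibitem[Tat95]{Tat95} D.~Tataru, \emph{Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\bibitem[Zha97]{Zha97} B.-Y. Zhang, \emph{Unique continuation properties of the nonlinear Schrödinger equation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 191--205.

\bibitem[ZS88]{ZS88} V.~E. Zakharov and E.~I. Schulman, \emph{On additional motion invariants of classical Hamiltonian wave systems}, Physica D \textbf{29} (1988), 283--320.

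\end{thebibliography}

\end{document}
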